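\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Opt}{\mathrm{Opt}}
\newcommand{\mn}[1]{\mathrm{min}^{[#1]}}

\begin{document}

\title{\bf Exponential accuracy of the random link approximation
for the Euclidean traveling salesman problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The shortest tour through $N$ random cities in the $d$-dimensional unit
hypercube has length asymptotic to $\beta_E(d)N^{1-1/d}$. Treating the
distances as independent gives the random link constant $\beta_{RL}(d)$.
In 1996, Cerf, Boutet de Monvel, Bohigas, Martin and Percus argued that
the relative difference between the two constants scales as $1/d^2$, and
conjectured the large $d$ expansion of $\beta_E(d)$ through order $1/d$.
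We prove that the difference is exponentially small:
$\beta_E(d)/\beta_{RL}(d)=1+O(0.96^d)$. This establishes the conjectured
expansion and rules out the predicted $1/d^2$ discrepancy. We obtain the
expansion of $\beta_E(d)$ to all orders in $1/d$, and give three
coefficients in closed form. The same results hold for Euclidean minimum
matching. The proof rests on a sum rule for the response of the cavity
fields, which shows that the Euclidean problem itself obeys the cavity
equation up to an exponentially small error.
\end{abstract}

\bigskip
\noindent PACS numbers: 02.60.Pn, 02.50.Cw, 75.10.Nr

\newpage
\section{Introduction}

The traveling salesman problem (TSP) asks for the shortest closed route
that passes once through each of $N$ cities. Two random ensembles have
received most of the attention. In the {\it Euclidean\/} TSP the cities
are independent uniform points of the $d$-dimensional unit hypercube. In
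the {\it random link\/} TSP the lengths $l_{ij}$ are themselves
independent, with $\Prob(l_{ij}<l)\sim\omega_d l^d$ at small $l$, where
$\omega_d=\pi^{d/2}/\Gamma(d/2+1)$ is the volume of the unit ball. In
both ensembles the optimum length divided by $N^{1-1/d}$ tends to a
constant, written $\beta_E(d)$ and $\beta_{RL}(d)$ respectively. The
cavity method determines $\beta_{RL}(d)$ \cite{MP86,KM,W09}. No formula
is known for $\beta_E(d)$ at any $d\ge2$.

Cerf, Boutet de Monvel, Bohigas, Martin and Percus \cite{Cerf} found the
two constants to be within about 2\% of each other in low dimensions.
From a heuristic analysis of local search they argued that the relative
difference scales as $1/d^2$, and they conjectured that
\begin{equation}
\label{conj}
\beta_E(d)=\sqrt{\frac{d}{2\pi e}}\,(\pi d)^{1/2d}
\left[1+\frac{2-\ln2-2\gamma}{d}+O\left(\frac1{d^2}\right)\right],
\end{equation}
with $\gamma$ Euler's constant. The leading behavior $\sqrt{d/2\pi e}$ is
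a theorem of Rhee \cite{Rhee}. We know of no earlier proof that reaches
the $1/d$ coefficient.

Our main result is that there are absolute constants $K$ and $d_0$ such
that, for all $d\ge d_0$,
\begin{equation}
\label{main}
\left|\frac{\beta_E(d)}{\beta_{RL}(d)}-1\right|
\le d^K\left(\frac{16}{27}\right)^{d/12}=O(0.96^d).
\end{equation}
Euclidean correlations therefore contribute at no order in $1/d$. We also
prove that there is an asymptotic expansion to all orders, beginning with
\begin{equation}
\label{series}
\beta_E(d)=\sqrt{\frac{d}{2\pi e}}\,(\pi d)^{1/2d}
\exp\left[\frac{c_1}{d}+\frac{c_2}{d^2}+\frac{c_3}{d^3}
+O\left(\frac1{d^4}\right)\right],
\end{equation}
where
\begin{equation}
\label{coeffs}
c_1=2-\ln2-2\gamma,\quad
c_2=\frac{\pi^2}{6}-\frac7{12},\quad
c_3=\frac5{12}-\frac{2\zeta(3)}3
-\frac12\left(\frac{\pi^2}6-\frac54\right)^2 .
\end{equation}
In particular (\ref{conj}) is true. The proof covers minimum matching at
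the same time, and (\ref{main}) holds for the matching constants too.

In the first part of the paper we study the Euclidean problem. We relax
it slightly, bound the response of the relaxed optimum to a local change,
and deduce an approximate cavity equation. In the second part we turn to
the random link problem. We write its cavity equation as the optimality
condition of a convex problem, so that every approximate solution has
nearly the same energy. This yields both (\ref{main}) and (\ref{series}).
Four supporting calculations are given in the appendices.

\section{The Euclidean TSP}
\label{sec:E}

\subsection{Scaling at large $N$ and large $d$}

The existence of $\beta_E(d)$ was proved by Beardwood, Halton and
Hammersley \cite{BHH}. The limit also holds in the mean, holds for
minimum matching, and is unchanged by periodic boundary conditions or by
taking a Poisson number of cities \cite{Jaillet,Yukich}. Recent rigorous
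work has concentrated on bounds in the plane \cite{GG,DC}. At large $d$,
the leading behavior was obtained for spanning trees and matching by
Bertsimas and van Ryzin \cite{BvR}, and for the TSP in \cite{Rhee}.
Penrose \cite{Penrose} showed that local statistics of the minimum
spanning tree converge to those of the independent model.

Finer information has come from non-rigorous work on matching. M\'ezard
and Parisi \cite{MP88} computed the effect of triangles, and Lucibello,
Parisi and Sicuro \cite{LPS} that of all polygons. It was observed in
\cite{BM,HBM} that loops of any fixed size contribute exponentially
little at large $d$. Those papers argued that the true error is
nevertheless of order $1/d^2$, and so is missed by the loop expansion.
The difficulty is that the graph of short links has long loops in
abundance, and an optimum may in principle be sensitive to all of them.
We shall need a bound on this sensitivity that is valid at all distances.

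We treat two problems together, writing $b=2$ for the TSP and $b=1$ for
minimum matching (with one city left out when $N$ is odd). Volumes are
measured by $\mu=\mbox{Lebesgue measure}/\omega_d$, so that a ball of
radius $l$ has measure $l^d$. All integrals over positions refer to
$\mu$. The cities form a Poisson process of intensity $\mu$ on a cubic
torus of measure $n$. If $L$ is the optimum length, then
\begin{equation}
\label{bhh}
\lim_{n\to\infty}\frac{\E L}{n}=\alpha_E\equiv\omega_d^{1/d}\beta_E(d).
\end{equation}

We use three standard facts about a Poisson process $H$ \cite{LP}. Here
$H+x$ is the process with a point added at $x$, carrying independent
marks if the process is marked. The {\it Mecke formula\/} states that
$\E\sum_{v\in H}F(v,H)=\int\E F(x,H+x)\dd x$, and similarly for sums over
pairs of distinct points. The {\it Poincar\'e inequality\/} states that
$\mathrm{Var}\,F\le\int\E[F(H+x)-F(H)]^2\dd x$. Finally, if the intensity
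is $\rho\mu$ and $F$ grows at most linearly with the number of points,
then $\partial_\rho\E F=\int\E[F(H+x)-F(H)]\dd x$.

\subsection{A relaxed problem}
\label{sec:relax}

Choose parameters $\theta$ and $\eps$ with
\begin{equation}
\label{params}
d^4\le\lambda\equiv\theta^d\le2d^4,\qquad
\frac{\eps_0}2\le\eps\le\eps_0\equiv\left(\frac{16}{27}\right)^{d/12}.
\end{equation}
We take $d$ large, so that $1\le\theta\le2$, and we take the side of the
torus larger than $10\theta$. The symbol $\tO(u)$ denotes a quantity of
absolute value at most $d^Ku$ for all large $d$, with $K$ an absolute
constant. Such bounds are uniform in $n$, $\theta$ and $\eps$.

Give each city $b$ {\it slots}. Give it also an independent Poisson set
of {\it exits}, whose prices $t$ have rate $\eps$ on $[-\theta,\theta]$.
A link occupies one slot at each of its two cities, and an exit occupies
one slot at its own city. A configuration is a set of links and exits
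that fits into the available slots. Its cost is the sum of its link
lengths and exit prices, plus $\theta/2$ for each empty slot.

Without exits this is the diluted problem of W\"astlund \cite{W09}. The
exits are rare, and their purpose is to probe the response of the
optimum. They are similar in spirit to the ghost field of percolation
theory \cite{AB} and to the weakly attached extra vertex of \cite{Weasy}.

Write $H$ for the instance (cities and exits), $C(H)$ for its minimum
cost and $\Opt(H)$ for its optimum, which is almost surely unique
(Appendix~\ref{app:trail}). Links longer than $\theta$ are never used.
Let $H^v$ be the instance with one slot of $v$ removed, and define
$H^{vu}$, or $H^S$ for a set $S$ of cities, in the same way. We write
$H-v$ when the city $v$ is deleted altogether. The {\it cavity field\/}
of $v$ is
\begin{equation}
\xi_v(H)=C(H)-C(H^v).
\end{equation}

Since the extra slot can be left empty, $\xi_v\le\theta/2$. For a lower
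bound, remove a slot of $v$ from $\Opt(H)$ together with its contents.
This gives $\xi_v\ge\theta/2$ if the slot is empty, $\xi_v\ge t$ if it
holds an exit of price $t$, and $\xi_v\ge l-\theta/2$ if it holds a link
of length $l$. Call an exit {\it cheap\/} if $t<-\theta/2$. Then
\begin{equation}
\label{range}
-\theta\le\xi_v\le\theta/2,\qquad
\xi_v\ge-\theta/2\ \mbox{ if $v$ has no cheap exit}.
\end{equation}
If a new exit $(v,t)$ is offered, it is used when $t<\xi_v(H)$ and unused
when $t>\xi_v(H)$, because
\begin{equation}
\label{offer}
C(H+(v,t))=\min\{C(H),\,t+C(H^v)\}=C(H)-(\xi_v(H)-t)_+ .
\end{equation}

\subsection{Sum rules for the cavity fields}

The one combinatorial fact we need is the following, proved in
Appendix~\ref{app:trail} by the usual alternating path argument:
\begin{equation}
\label{exchange}
\mbox{\it $\Opt(H)$ and $\Opt(H^v)$ differ in at most one exit.}
\end{equation}
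This holds whatever the numbers of slots. If a city $z$ is added and is
linked to the set $S$ in $\Opt(H+z)$, the rest of that optimum is
$\Opt(H^S)$. Since $|S|\le2$, adding a city changes the status of at most
two exits of $H$.

For $u\ne v$, let $I_{vu}=\xi_u(H)-\xi_u(H^v)$. Fix the positions of the
cities and average over the exits, an average we denote by $\E_{\rm ex}$.
By (\ref{offer}), a new exit $(u,t)$ is used in just one of the instances
$H$ and $H^v$ when $t$ lies in an interval of length $|I_{vu}|$. By
(\ref{range}) this interval is inside $[-\theta,\theta]$. The Mecke
formula for the exits therefore identifies
$\eps\sum_{u\ne v}\E_{\rm ex}|I_{vu}|$ as the mean number of exits away
from $v$ on which the two optima differ. From (\ref{exchange}) we obtain
the sum rule
\begin{equation}
\label{sum1}
\sum_{u\ne v}\E_{\rm ex}|I_{vu}|\le\frac1\eps .
\end{equation}
The sum runs over all cities, however far from $v$.

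We shall also need a bound that holds instance by instance. To get one we
smooth the fields. Let $\sigma$ be a second, independent family of exits
with the much smaller rate $\eps^2$, and put
\begin{equation}
\bar\xi_u(H)=\E_\sigma\,\xi_u(H+\sigma).
\end{equation}
Now repeat the preceding argument for the pair $H$, $H+z$. Hold both
fixed, along with the exits of $\sigma$ at $z$, and apply the Mecke
formula to the rest of $\sigma$. At most two of those exits change
status, so almost surely
\begin{equation}
\label{sum2}
\sum_{u\in H}\left|\bar\xi_u(H+z)-\bar\xi_u(H)\right|\le\frac2{\eps^2}.
\end{equation}

The smoothing changes the fields very little. To see this, let the exits
of $\sigma$ arrive one at a time as the total rate increases from $\eps$
to $\eps+\eps^2$. By (\ref{offer}), an arrival $(u,t)$ with $u\ne v$
changes $\xi_v$ by $(\xi_u(H^v)-t)_+-(\xi_u(H)-t)_+$, where $H$ is the
current instance. This is at most $|I_{vu}|$ in absolute value. An
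arrival at $v$ changes $\xi_v$ by at most $2\theta$. Since (\ref{sum1})
holds at each intermediate rate,
\begin{equation}
\label{smooth}
\E_{\rm ex}|\bar\xi_v-\xi_v|
\le2\theta\eps^2\left(\frac1\eps+2\theta\right)=O(\eps).
\end{equation}

\subsection{Adding a city}

The geometry of high dimensions enters through one estimate, proved in
Appendix~\ref{app:spheres}. For a Borel set $D\subset[0,\theta]^2$ of
area $|D|$, let $k_D(c)=\mu\{x:(|x-c|,|x|)\in D\}$. Then, in $L^2(\mu)$,
\begin{equation}
\label{geom}
\|k_D\|_2\le\kappa\,|D|,\qquad
\kappa=3d^2\lambda^{3/2}\left(\frac{16}{27}\right)^{d/4}=\tO(\eps^3).
\end{equation}
For $D=[0,\theta]^2$ we write simply $k$. Thus $k(c)$ is the overlap of
two balls of radius $\theta$ whose centers differ by $c$.

Let $B$ be the ball of radius $\theta$ about the origin $o$. Suppose that
weights $w_{vu}(H)\ge0$ are attached to the ordered pairs of distinct
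cities, by a rule that commutes with translations. Averaging over the
center of the ball and applying the Cauchy--Schwarz inequality gives
\begin{equation}
\label{pairs}
\E\sum_{v,u\in B}w_{vu}
=\frac1n\,\E\sum_{v,u}w_{vu}\,k(v-u)
\le\theta^2\kappa\left(\frac1n\,\E\sum_{v,u}w_{vu}^2\right)^{1/2},
\end{equation}
where we used $\E\sum_{v\ne u}k(v-u)^2=n\|k\|_2^2$. Take
$w_{vu}=|I_{vu}|\le2\theta$. By (\ref{sum1}), the quantity
$\Delta=\sum_{v,u\in B}|I_{vu}|$ satisfies
\begin{equation}
\label{Delta}
\E\Delta\le\theta^2\kappa\,(2\theta/\eps)^{1/2}=\tO(\eps).
\end{equation}

Now add a city at $o$. Let $\mn{j}$ denote the $j$th smallest of a family
of numbers, replaced by $\theta/2$ if it is larger than $\theta/2$ or
does not exist. Put
\begin{equation}
s_j=\mn{j}\{\,|v|-\xi_v(H):v\in H\,\}.
\end{equation}
Only cities in $B$ affect $s_j$. If $o$ has $i\le b$ slots and no exit,
the optimum cost is the minimum of
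\[
C(H^S)+\sum_{v\in S}|v|+(i-|S|)\,\theta/2
\]
over sets $S$ of at most $i$ cities in $B$. We have $C(H^v)=C(H)-\xi_v$
and $C(H^{vu})=C(H)-\xi_v-\xi_u+I_{vu}$. The minimum is therefore within
$\Delta$ of $C(H)+s_1+\dots+s_i$. The city $o$ has an exit with
probability at most $2\theta\eps$, and all the cost differences involved
are bounded by (\ref{range}). Taking $i=b$ and $i=b-1$, we conclude that
\begin{equation}
\label{addone}
\E\Bigl|C(H+o)-C(H)-\sum_{j\le b}s_j\Bigr|=\tO(\eps),\qquad
\E|\xi_o(H+o)-s_b|=\tO(\eps).
\end{equation}

This suggests a prediction for the field of a city added at any point
$x$, built from the smoothed fields:
\begin{equation}
\phi(x,H)=\mn{b}\{\,|x-u|-\bar\xi_u(H):u\in H\,\}
\in[-\theta/2,\theta/2].
\end{equation}
Write $\phi=\phi(o,H)$. An order statistic moves by no more than its
largest-moving argument, so (\ref{smooth}) and (\ref{addone}) give
\begin{equation}
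\label{predict}
\E|\phi-s_b|\le\E\sum_{u\in B}|\bar\xi_u-\xi_u|=\tO(\eps),\qquad
\E|\xi_o(H+o)-\phi|=\tO(\eps).
\end{equation}
We may use the same prediction for each neighbor of $o$. Define
$\tilde s_j=\mn{j}\{|v|-\phi(v,H-v):v\in H\}$. By the Mecke formula and
translation invariance,
\begin{equation}
\label{stilde}
\E|s_j-\tilde s_j|\le\E\sum_{v\in B}|\xi_v(H)-\phi(v,H-v)|
=\lambda\,\E|\xi_o(H+o)-\phi|=\tO(\eps).
\end{equation}

\subsection{Distribution of the cavity fields}
\label{sec:poisson}

The cavity method assumes that the neighbors of $o$ carry independent
fields. We now prove the consequence of this assumption that is actually
needed. Fix $a\in[-\theta/2,\theta/2)$, and let $J$ be the number of
cities with $|v|-\phi(v,H-v)\le a$. {\it Uniformly in $a$, the law of $J$
is within total variation distance $\tO(\eps)$ of the Poisson law with
mean}
\begin{equation}
\label{Gdef}
G(a)=\E(a+\phi)_+^d .
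\end{equation}

For a center $c$, consider the random set and its response to a new city,
\[
A_c(H)=\{x:|x-c|-\phi(x,H)\le a\},\qquad
Z_c(z)=\mu\bigl(A_c(H+z)\,\triangle\,A_c(H)\bigr).
\]
We drop the subscript when $c=o$. Then $A(H)\subset B$, and $J$ counts
the cities with $v\in A(H-v)$. Since $\phi(x,H)$ has the same law at
every $x$, we have $\E\mu(A)=G(a)$.

Put $l=|x-c|$. The point $x$ belongs to $A_c(H)$ exactly when
$l\le a+\theta/2$ and fewer than $b$ cities $u$ satisfy
$|x-u|<l-a+\bar\xi_u(H)$. The right side of the last inequality is then
at most $\theta$. So if adding $z$ changes the membership of $x$, either
$(l,|x-z|)\in[0,\theta]^2$, or $(l,|x-u|)\in D_u$ for some $u\in H$,
where
\[
D_u=\{(l,l')\in[0,\theta]^2:\ l'-l+a\mbox{ lies between }
\bar\xi_u(H)\mbox{ and }\bar\xi_u(H+z)\}.
\]
Hence $Z_c(z)\le k(c-z)+\sum_uk_{D_u}(c-u)$. The sets $D_u$ do not depend
on $c$, and by (\ref{sum2}) their areas add up to at most
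$2\theta/\eps^2$. The triangle inequality in $L^2$ and (\ref{geom}) give,
almost surely,
\[
\left(\int Z_c(z)^2\dd c\right)^{1/2}
\le\eta\equiv\kappa\left(\theta^2+\frac{2\theta}{\eps^2}\right)=\tO(\eps).
\]
Because $\E Z_c(z)^2$ depends only on $z-c$, we may integrate over $z$
in place of $c$. Together with the Poincar\'e inequality, this shows that
\begin{equation}
\label{variance}
\mathrm{Var}\,\mu(A)\le\int\E Z(z)^2\dd z\le\eta^2 .
\end{equation}

We finish with the Stein--Chen method \cite{BHJ}: the total variation
distance from $J$ to the Poisson law of mean $G$ is at most the supremum
of $|\E[Jf(J)-Gf(J+1)]|$ over functions with $|f|\le1$. By the Mecke
formula,
\[
\E[Jf(J)]=\int_B\E\bigl[\mathbf 1\{x\in A(H)\}\,f(1+J^x)\bigr]\dd x,
\]
where $J^x$ counts the cities $v\in H$ with $v\in A(H-v+x)$. A second use
of the Mecke formula gives $\E|J^x-J|\le\E Z(x)$. Replacing $J^x$ by $J$
therefore costs at most $2\int_B\E Z(x)\dd x\le2\sqrt\lambda\,\eta$. What
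remains is $\E[\mu(A)f(J+1)]$, and by (\ref{variance}) this is within
$\eta$ of $G(a)\,\E f(J+1)$. The total error is $\tO(\eps)$, as claimed.

\subsection{An approximate cavity equation}
\label{sec:approx}

Let $g_j$ have the Gamma density $t^{j-1}e^{-t}/(j-1)!$, so that a
Poisson variable of mean $G$ is at least $j$ with probability
$\Prob(g_j\le G)$. Let $g$ and $g'$ be independent copies of $g_b$. For a
bounded function $X$ on $(0,\infty)$, we abbreviate $X(g)$ and $X(g')$ to
$X$ and $X'$, and write $\E'$ for the average over $g'$ alone. Define the
{\it residual\/} and the {\it energy\/} of $X$ by
\begin{equation}
\label{resid}
r(g)=g-\E'(X+X')_+^d,\qquad
\cE(X)=\frac{d}{2(d+1)}\,\E(X+X')_+^{d+1}.
\end{equation}
Up to a change of scale, $r=0$ is the Krauth--M\'ezard equation
\cite{KM}, written for the inverse of their order parameter. By the
symmetry between $g$ and $g'$,
\begin{equation}
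\label{ident}
\E[(g-r)X]=\tfrac12\,\E(X+X')_+^{d+1}=(1+1/d)\,\cE(X).
\end{equation}

The function $G$ of (\ref{Gdef}) is continuous and nondecreasing, with
$G(-\theta/2)=0$. For the rest of this section let $X$ be its truncated
inverse,
\begin{equation}
\label{Xdef}
X(g)=\min\bigl\{\theta/2,\ \inf\{a:G(a)\ge g\}\bigr\},
\quad\mbox{so that}\quad G(X(g))=\min\{g,G(\theta/2)\}.
\end{equation}
We show that $X$ has a small residual.

Write $U\approx V$ if the laws of $U$ and $V$ can be coupled so that
$\E|U-V|=\tO(\eps)$. Equivalently, their distribution functions are
within $\tO(\eps)$ in $L^1$. For $-\theta/2\le a<\theta/2$, the event
$\tilde s_j\le a$ is the event $J\ge j$, and $X(g_j)\le a$ means
$g_j\le G(a)$. Section~\ref{sec:poisson} thus gives
$\tilde s_j\approx X(g_j)$. With (\ref{predict}) and (\ref{stilde}),
\begin{equation}
\label{laws}
s_j\approx X(g_j)\quad(j\le b),\qquad \xi_o(H+o)\approx\phi\approx X(g).
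\end{equation}
For $a,x\le\theta/2$ the function $(a+x)_+^d$ has derivative at most
$d\lambda$ in $x$. Hence, uniformly in $a\le\theta/2$,
\begin{equation}
\label{Gclose}
G(a)=\E'(a+X')_+^d+\tO(\eps).
\end{equation}

Next we check that the truncation at $\theta/2$ is harmless. Put
$a_1=4^{1/d}/2$ and $a_2=\theta/2-1/d$, so that $a_1<a_2$. If
$G(a_1)\le1$, then $\Prob(X>a_1)\ge\Prob(g>1)\ge1/e$, and (\ref{Gclose})
gives $G(a_1)\ge4/e-o(1)$, a contradiction. So $G(a_1)>1$. The ratio
$(a_2+\phi)/(a_1+\phi)$ decreases in $\phi$ on $(-a_1,\theta/2]$, and
therefore
\[
G(a_2)\ge G(a_1)\left(\frac{\theta-1/d}{(\theta+4^{1/d})/2}\right)^d
\ge(1-o(1))\,\frac{\sqrt\lambda}{2e}\ge\frac{d^2}6 .
\]
Since $g$ has an exponential tail,
\begin{equation}
\label{tail}
\Prob(X>\theta/2-1/d)\le\eps,\qquad \E\bigl(g-G(\theta/2)\bigr)_+\le\eps .
\end{equation}
Setting $a=X(g)$ in (\ref{Gclose}) and using (\ref{Xdef}) and
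(\ref{tail}), we arrive at
\begin{equation}
\label{approxcav}
|X|\le1,\qquad \E|r|=\tO(\eps).
\end{equation}

The mean cost of adding a city can be written in terms of the same
function. The densities of $g_1,\dots,g_b$ at $t$ add up to $\Prob(g>t)$.
Using the formula for the integral of an inverse function,
\begin{align*}
\sum_{j\le b}\E X(g_j)=\E\int_0^gX(t)\dd t
&=\E\left[gX-\int_{-\theta/2}^{X}G(a)\dd a\right]\\
&=\E[gX]-\frac{\E(X+X')_+^{d+1}}{d+1}+\tO(\eps),
\end{align*}
where the last step is (\ref{Gclose}). By (\ref{ident}) and
(\ref{approxcav}), the first term is $(1+1/d)\cE(X)+\tO(\eps)$. The
second is $(2/d)\cE(X)$. So (\ref{addone}) and (\ref{laws}) yield
\begin{equation}
\label{chem}
\E[C(H+o)-C(H)]=(1-1/d)\,\cE(X)+\tO(\eps).
\end{equation}

\subsection{From the relaxed optimum to a tour}

The configuration $\Opt(H)$ may have exits, empty slots and, when $b=2$,
closed subtours. We show that each of these defects occurs $n\tO(\eps)$
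times on average. For exits this is immediate, since only $2\theta\eps n$
are offered on average.

If $o$ has an empty slot in $\Opt(H+o)$, then $\xi_o(H+o)=\theta/2$. By
(\ref{laws}), (\ref{tail}) and Markov's inequality, this has probability
at most $\eps+d\,\tO(\eps)=\tO(\eps)$. The Mecke formula turns this into
the required bound on empty slots.

Subtours need a separate argument, since allowing them strictly lowers
the Euclidean constant in every fixed dimension $d\ge2$ \cite{FP}. Let
$\mathcal P$ be the set of ordered pairs $(v,u)$ of distinct cities that
have no cheap exit and are joined by a path of links in $\Opt(H^{vu})$.
Suppose a cheap exit is added at each member of such a pair. By
(\ref{range}) and (\ref{offer}) both are used, and the rest of the
optimum is $\Opt(H^{vu})$. The two exits then belong to the same
connected component.

A component with $j$ cities has at least $j-1$ links, and so uses at most
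two exits. The number of ordered pairs of cheap exits used in a common
component is therefore at most the number of cheap exits. The Mecke
formula for pairs of exits gives
\begin{equation}
(\eps\theta/2)^2\,\E|\mathcal P|\le n\,\eps\theta/2,
\qquad\mbox{so that}\qquad \E|\mathcal P|\le2n/\eps .
\end{equation}

Now suppose that $o$ lies on a cycle of $\Opt(H+o)$, between the cities
$v,u\in B$. Deleting $o$ leaves $\Opt(H^{vu})$, which contains a path
from $v$ to $u$. Neither city has a cheap exit, for using it in place of
the link to $o$ would lower the cost. Thus $(v,u)\in\mathcal P$. Applying
(\ref{pairs}) to the indicator of $\mathcal P$, we find that $o$ lies on
a cycle with probability at most $\theta^2\kappa(2/\eps)^{1/2}=\tO(\eps)$.
The mean number of cities on cycles, and hence of cycles, is
$n\tO(\eps)$.

Appendix~\ref{app:patch} shows that this many defects can be repaired at
a mean cost of $n\tO(\eps)$. The links of $\Opt(H)$ have total length at
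most $C(H)$ plus $\theta$ for each exit, so $\E L\le\E C(H)+n\tO(\eps)$.
Conversely, a tour or a matching is a configuration, so
$C(H)\le L+2\theta$. (The constant allows for an unmatched city, or for
fewer than three cities.) By (\ref{bhh}), as $n\to\infty$ at fixed $d$,
\begin{equation}
\label{relaxed}
\frac{\E C(H)}n=\alpha_E+\tO(\eps)+o(1).
\end{equation}

\subsection{Extracting $\beta_E(d)$}

We pass from the cost of one city to the total cost by varying the
density, an idea related to the use of Crofton's method in \cite{BvR}.
Let $H_\rho$ be the instance with intensity $\rho\mu$, where
$1\le\rho\le2$, and with $\theta=d^{4/d}$ and $\eps=\eps_0$. Multiplying
all lengths and prices by $\rho^{1/d}$ gives an instance of unit
intensity on a torus of measure $\rho n$. Its parameters are
$\lambda=\rho d^4$ and $\eps=\rho^{-1/d}\eps_0$, which satisfy
(\ref{params}). Thus (\ref{relaxed}) and (\ref{chem}) become
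\begin{align*}
n^{-1}\,\E C(H_\rho)&=\rho^{1-1/d}\alpha_E+\tO(\eps_0)+o(1),\\
n^{-1}\,\partial_\rho\E C(H_\rho)
&=(1-1/d)\,\rho^{-1/d}\,\cE(X_{\rho,n})+\tO(\eps_0).
\end{align*}
By (\ref{approxcav}) there is an absolute constant $K_1$ such that every
$X_{\rho,n}$ lies in the class
$\mathcal S=\{X:|X|\le1,\ \E|r|\le d^{K_1}\eps_0\}$. Integrate the second
line over $1\le\rho\le2$, compare with the first, divide by
$2^{1-1/d}-1$, and let $n\to\infty$. The result is
\begin{equation}
\label{sandwich}
\inf_{X\in\mathcal S}\cE(X)-\tO(\eps_0)\ \le\ \alpha_E\ \le\
\sup_{X\in\mathcal S}\cE(X)+\tO(\eps_0).
\end{equation}
It remains to show that $\cE$ is nearly constant on $\mathcal S$, and to
identify its value.

\section{The random link TSP}

\subsection{Solution via the cavity equations}

The cavity solution of the random link TSP is due to M\'ezard and Parisi
\cite{MP86} and to Krauth and M\'ezard \cite{KM}. At $d=1$, the limiting
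cost was established by Aldous for matching \cite{Aldous} and by
W\"astlund for the TSP \cite{W10}. W\"astlund treated both problems for
all $d\ge1$ in \cite{W09}; see also \cite{W12,PW}.

In our units his result is as follows. The constant
$\alpha_{RL}=\omega_d^{1/d}\beta_{RL}(d)$ exists as a limit in
probability. For any $\theta>0$, the distributional equation
\begin{equation}
\label{rde}
\xi\stackrel{\rm law}{=}\mn{b}\{l_i-\xi_i\}
\end{equation}
has a unique solution. Here the $l_i$ form a Poisson process with $l^d$
points in $[0,l]$ on average, the $\xi_i$ are independent copies of
$\xi$, and $\mn{b}$ includes the truncation at $\theta/2$. With $\xi'$ an
independent copy of $\xi$,
\begin{equation}
\label{wast}
\alpha_{RL}=\lim_{\theta\to\infty}\frac d2\int_0^\infty
l^d\,\Prob(\xi+\xi'\ge l)\dd l
=\lim_{\theta\to\infty}\frac{d}{2(d+1)}\,\E(\xi+\xi')_+^{d+1}.
\end{equation}
We use this only to identify the constant in (\ref{main}). The proof of
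the Euclidean expansion (\ref{series}) does not depend on it.

\subsection{A variational form of the cavity equations}

Let $d\ge4$ and $p=1+1/d$. Call a symmetric function $Q(g,g')\ge0$
admissible if $\E'Q(g,g')=g$, and define
\begin{equation}
\label{varia}
\alpha_*=\inf_{Q\ \rm admissible}\ \frac1{2p}\,\E\,Q^p .
\end{equation}
This is a convex problem of the kind met in regularized optimal
transport. We claim that {\it every bounded function $X$ satisfies}
\begin{equation}
\label{cert}
\cE(X)+\E[rX]\le\alpha_*,\qquad
(2p\,\alpha_*)^{1/p}\le\bigl(2p\,\cE(X)\bigr)^{1/p}
+3\,(\E|r|)^{1-4/(d+1)}.
\end{equation}

For the first bound, take any admissible $Q$. Young's inequality gives
\[
\E[gX]=\tfrac12\,\E[Q\,(X+X')]
\le\frac{\E Q^p}{2p}+\frac{\E(X+X')_+^{d+1}}{2(d+1)}
=\frac{\E Q^p}{2p}+\frac{\cE(X)}d .
\]
By (\ref{ident}) the left side is $p\,\cE(X)+\E[rX]$, and the bound
follows.

For the second, start from $Q_0=(X+X')_+^d$, for which
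$\E Q_0^p=2p\,\cE(X)$ and $\E'Q_0=g-r$. We correct the marginal by the
rounding procedure of Altschuler, Weed and Rigollet \cite{AWR}. Let
$h(g)=\min\{1,g/(g-r)\}$, with $h=1$ where $g-r=0$, and put
\[
Q_1=h(g)h(g')\,Q_0,\qquad q(g)=g-\E'Q_1,\qquad
Q=Q_1+\frac{q(g)q(g')}{\E q}.
\]
The last term is omitted if $\E q=0$. Then $0\le q\le g$ and $Q$ is
admissible. Since $1-h(g)h(g')\le(1-h(g))+(1-h(g'))$,
\[
\E q\le\E r+2\,\E[(1-h)(g-r)]=\E r+2\,\E(-r)_+=\E|r| .
\]
H\"older's inequality gives $\E q^p\le(\E q)^{1-1/d}(\E q^2)^{1/d}$, and
$\E q^2\le\E g^2\le6$. Consequently
\[
\|Q\|_p\le\|Q_0\|_p+\frac{\|q\|_p^2}{\E q}
\le\|Q_0\|_p+6^{2/(d+1)}(\E q)^{1-4/(d+1)},
\]
which completes the proof of (\ref{cert}).

The first consequence is a stability estimate. Suppose that $|X|\le1$ and
$\E|r|\le\delta$, where $e^{-d}\le\delta\le1$. Then $\cE(X)\le3$ by
(\ref{ident}), and $\delta^{-4/(d+1)}\le e^4$. So (\ref{cert}) gives,
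with an absolute constant $K_2$,
\begin{equation}
\label{stable}
|\cE(X)-\alpha_*|\le K_2\,\delta .
\end{equation}

The second consequence is a formula for the random link constant. Fix
$d\ge4$, let $\xi$ solve (\ref{rde}), put $G(a)=\E(a+\xi)_+^d$, and
define $X$ by (\ref{Xdef}). The numbers $l_i-\xi_i$ form a Poisson
process with $G(a)$ points below $a$ on average. Hence $\xi$ has exactly
the law of $X(g)$, and $r=(g-G(\theta/2))_+$. Wherever $r>0$ we have
$X=\theta/2$, so $\E[rX]\ge0$. Moreover
$G(\theta/2)\ge\theta^d\,\Prob(g>G(\theta/2))$, which forces
$G(\theta/2)\to\infty$, and so $\E|r|\to0$, as $\theta\to\infty$. By
(\ref{cert}), $\cE(X)\to\alpha_*$. Comparing with (\ref{wast}),
\begin{equation}
\label{RLstar}
\alpha_{RL}=\alpha_* .
\end{equation}

\subsection{Dimensional dependence}
\label{sec:expand}

Formal $1/d$ solutions of the cavity equations were found in \cite{Cerf}
to first order for the TSP, and in \cite{HBM} to second order for
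matching. With (\ref{stable}) such calculations become proofs, and they
can be carried to any order.

Put $s=1/d$. Let $\langle F\rangle=\E[gF(g)]/b$, which is the average
under the law of $g_{b+1}$, and let $\langle\cdot\rangle'$ be the same
average over $g'$. With $\psi$ the digamma function, the variable
$y=\ln g-\psi(b+1)$ has
\begin{equation}
\langle y\rangle=0,\qquad
m_2\equiv\langle y^2\rangle=\psi'(b+1),\qquad
m_3\equiv\langle y^3\rangle=\psi''(b+1).
\end{equation}
We look for a formal solution
\begin{equation}
\label{ansatz}
X=R\,\Bigl(\frac12+s\sum_{j\ge0}s^jY_j(y)\Bigr),\qquad
\ln R=s\Bigl(2\psi(b+1)-\ln b-\sum_{j\ge1}s^j\Lambda_j\Bigr),
\end{equation}
where $Y_0=y$, the $Y_j$ are polynomials with $\langle Y_j\rangle=0$, and
the $\Lambda_j$ are numbers. Let $S_j=Y_j(y)+Y_j(y')$, and define $T_j$
by
\[
\frac1s\ln\Bigl(1+s\sum_{j\ge0}s^jS_j\Bigr)=S_0+\sum_{j\ge1}s^jT_j .
\]
Each $T_j$ equals $S_j$ plus a polynomial in $S_0,\dots,S_{j-1}$. We have
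$(X+X')^d=(gg'/b)\exp\sum_js^j(T_j-\Lambda_j)$, so the equation $r=0$
reads
\begin{equation}
\label{formal}
\Bigl\langle\exp\sum_{j\ge1}s^j(T_j-\Lambda_j)\Bigr\rangle'=1 .
\end{equation}
At order $s^j$ this says $Y_j-\Lambda_j+P_j=0$, where $P_j$ is a
polynomial in $y$ fixed by the lower orders. The unique solution is
$\Lambda_j=\langle P_j\rangle$ and $Y_j=\Lambda_j-P_j$.

To obtain an actual function, fix $m$, cut both sums in (\ref{ansatz}) at
$j=m$, and replace $y$ by the nearest point of $[-\ln^2d,\ln^2d]$. Then
$X=1/2+o(1)$ uniformly. By Taylor's formula, $(X+X')^d$ agrees with its
expansion through order $s^m$, in the clipped variables, up to a relative
error of $s^{m+1}$ times a power of $\ln d$. Clipping occurs with
probability $O(e^{-\ln^2d})$, and the clipped value of $g$ is at most
$1+g$. By the Cauchy--Schwarz inequality, removing the clipping from the
finitely many terms of the expansion changes them in $L^1$ by less than
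any power of $s$.

It follows from (\ref{formal}) that $\E|r|=O(s^m)$, and from
$\langle Y_j\rangle=0$ that $\E[gX]=bR/2+O(s^m)$. Now (\ref{ident}) and
(\ref{stable}) give $\alpha_*=bR/[2(1+s)]+O(s^m)$. Since $m$ is
arbitrary, this is an asymptotic expansion to all orders. With the values
of $\Lambda_1$ and $\Lambda_2$ from Appendix~\ref{app:coeffs}, it begins
\begin{equation}
\label{alphaseries}
\alpha_*=\frac{b}{2(1+s)}\exp\left[\bigl(2\psi(b+1)-\ln b\bigr)s+m_2s^2
+\Bigl(\frac{m_3}3-\frac{m_2^2}2\Bigr)s^3+O(s^4)\right].
\end{equation}

\subsection{Large $d$ accuracy of the random link approximation}

We can now assemble the results. Apply (\ref{stable}) with
$\delta=d^{K_1}\eps_0$, which lies between $e^{-d}$ and $1$ for large
$d$. Every $X\in\mathcal S$ then has $\cE(X)=\alpha_*+\tO(\eps_0)$, and
(\ref{sandwich}) becomes
\begin{equation}
\label{final}
\alpha_E=\alpha_*+\tO(\eps_0).
\end{equation}
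By (\ref{RLstar}) and (\ref{alphaseries}), $\alpha_{RL}=\alpha_*\to b/2$.
Since $(16/27)^{1/12}<0.958$, this proves (\ref{main}) for both $b=2$ and
$b=1$.

For the expansion of $\beta_E(d)=\omega_d^{-1/d}\alpha_E$, Stirling's
formula gives
\[
\omega_d^{-1/d}=\sqrt{\frac d{2\pi e}}\,(\pi d)^{1/2d}
\exp\left[\frac1{6d^2}+O\left(\frac1{d^4}\right)\right],
\]
and this too continues to all orders. Combining it with
(\ref{alphaseries}) and (\ref{final}), we obtain (\ref{series}) with an
overall factor $b/2$ and with
\begin{equation}
c_1=2\psi(b+1)-\ln b-1,\qquad c_2=m_2+\frac23,\qquad
c_3=\frac{m_3-1}3-\frac{m_2^2}2 .
\end{equation}
For the TSP, $\psi(3)=3/2-\gamma$, $m_2=\pi^2/6-5/4$ and
$m_3=9/4-2\zeta(3)$, which gives (\ref{coeffs}). For minimum matching,
$\psi(2)=1-\gamma$, $m_2=\pi^2/6-1$ and $m_3=2-2\zeta(3)$, so that
\begin{equation}
c_1=1-2\gamma,\qquad c_2=\frac{\pi^2}6-\frac13,\qquad
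c_3=\frac13-\frac{2\zeta(3)}3-\frac12\left(\frac{\pi^2}6-1\right)^2 .
\end{equation}
The first two matching coefficients agree with the formal random link
series of \cite{HBM}.

\section{Summary and conclusions}

Our first aim was to determine how well the random link model describes
the Euclidean TSP at large $d$. We have proved that the relative error is
$O(0.96^d)$. The bound $O(1/d^2)$ proposed in \cite{Cerf} is thus
correct, but the $1/d^2$ discrepancy expected there is absent, as is the
one expected for minimum matching in \cite{BM,HBM}. The argument needs no
estimate of a correlation length. Exits of rate $\eps$ change the cost by
$\tO(\eps)$ per city and limit the total response to a local change to a
power of $1/\eps$. That response acts on a new city only through overlaps
of spheres, which are exponentially small, and so $\eps$ can be taken
exponentially small as well.

Our second aim was to compute $\beta_E(d)$ at large $d$. The variational
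formula (\ref{varia}) turns formal solutions of the cavity equation into
two-sided bounds. This proves the conjecture (\ref{conj}) and extends it
to every order in $1/d$.

Several questions remain open. First, our estimates are asymptotic: the
factor $d^K$ makes them uninformative in the dimensions that have been
simulated, and they do not improve the known values of $\beta_E(2)$ or
$\beta_E(3)$. Second, we do not expect the rate in (\ref{main}) to be
sharp. The frequency of triangles suggests $(3/4)^{d/2}$ up to powers of
$d$. Third, we have not determined the sign of the error, which was
argued in \cite{Cerf} to satisfy $\beta_E(d)<\beta_{RL}(d)$. Finally, it
would be interesting to know whether the distribution of link lengths in
the optimum tour approaches its random link form equally fast.

\appendix

\section{Uniqueness and the exchange property}
\label{app:trail}

The costs of two distinct configurations differ by a nonempty signed sum
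of terms $l-\theta$, one for each link on which they differ, and
$t-\theta/2$, one for each such exit. Almost surely no such sum vanishes.
This is clear if an exit is involved. Otherwise, regard the sum as a
function of one randomly placed city $v$ that appears in it. On each of
finitely many pieces of the torus it equals a constant plus
$\sum_i\pm|v-u_i|$, with distinct $u_i\in\mathbb R^d$. This expression is
real analytic on the connected set $\mathbb R^d\setminus\{u_i\}$. It is
not constant, being singular at the $u_i$. Its zeros therefore have
measure zero.

To prove (\ref{exchange}), let $M=\Opt(H)$ and $M'=\Opt(H^v)$. At each
city, pair the incident members of $M\setminus M'$ with those of
$M'\setminus M$ until one kind runs out. Following the pairs splits
$M\triangle M'$ into alternating trails. A trail is either closed or has
two ends, and each end is an unpaired incidence at a city or the outer
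end of an exit.

Let $T$ be one of the trails. The unpaired incidences at a city are all
of one kind, so at every city the degrees of $M\triangle T$ and
$M'\triangle T$ lie between those of $M$ and $M'$. Thus $M\triangle T$ is
a configuration of $H$. Likewise $M'\triangle T$ is a configuration of
$H^v$, unless $M$ fills all the slots of $v$ and $T$ contains all the
unpaired incidences at $v$. In that exceptional case there is at least
one such incidence.

The changes in cost from $M$ to $M\triangle T$ and from $M'$ to
$M'\triangle T$ are opposite and nonzero. If both moves were allowed, one
of them would improve an optimum. Every trail is therefore exceptional.
So there is at most one trail, one of its ends is at $v$, and it contains
at most one exit.

\section{Overlaps of spheres}
\label{app:spheres}

Since the side of the torus exceeds $10\theta$, we may prove (\ref{geom})
in $\mathbb R^d$. Let $\nu_l$ be the uniform measure on the sphere of
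radius $l$ with total mass $d\,l^{d-1}$, so that $\mu=\int\nu_l\dd l$.
Then $k_D$ is the density, with respect to $\mu$, of
$\iint_D\nu_l*\nu_{l'}\dd l\dd l'$. It suffices to show that the density
of $\nu_l*\nu_{l'}$ has $L^2$ norm at most $\kappa$ for
$0<l,l'\le\theta$. By Plancherel's theorem and the Cauchy--Schwarz
inequality,
\[
\|\nu_l*\nu_{l'}\|_2^2\le\|\nu_l*\nu_l\|_2\,\|\nu_{l'}*\nu_{l'}\|_2,
\]
so we may take $l=l'$.

Let $U$ and $U'$ be independent uniform unit vectors. Their scalar
product has density $C_d(1-t^2)^{(d-3)/2}$, where
$C_d=\Gamma(d/2)/[\sqrt\pi\,\Gamma((d-1)/2)]\le\sqrt d$. The length
$w=|U+U'|$ therefore has density
\[
f(w)=C_d\,w^{d-2}(1-w^2/4)^{(d-3)/2},\qquad0\le w\le2 .
\]
The density of $U+U'$ with respect to $\mu$ is $f(w)/(d\,w^{d-1})$, and
its squared norm is
\[
\int_0^2\frac{f(w)^2}{d\,w^{d-1}}\dd w
=\frac{C_d^2}d\int_0^2\bigl[w(1-w^2/4)\bigr]^{d-3}\dd w
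\le2\left(\frac{16}{27}\right)^{(d-3)/2}.
\]
Here we used that $w(1-w^2/4)$ has maximum $\sqrt{16/27}$, at
$w=2/\sqrt3$. Restoring the masses and the scale, and using $\theta\ge1$,
\[
\|\nu_l*\nu_l\|_2\le(d\,l^{d-1})^2\,l^{-d/2}\,\sqrt2
\left(\frac{16}{27}\right)^{(d-3)/4}
\le3d^2\lambda^{3/2}\left(\frac{16}{27}\right)^{d/4}.
\]

\section{Repairing the defects}
\label{app:patch}

We first recall a classical worst-case bound. Given $j\ge2$ points in the
unit cube, divide each side into $\lceil j^{1/d}\rceil-1\ge j^{1/d}/2$
equal parts. Two of the points share a cell, and so lie within
$2\sqrt d\,j^{-1/d}$ of each other. One of them can be inserted into a
tour of the remaining points at no more than twice this cost. By
induction, the $j$ points have a tour of length at most
$8\sqrt d\,j^{1-1/d}$. Our torus has side $(n\omega_d)^{1/d}\le2n^{1/d}$,
so any set $V$ of cities has a tour of length at most
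\[
\tau(V)=16\sqrt d\;n\,(|V|/n)^{1-1/d}.
\]
If $\E|V|=n\tO(\eps)$, then Jensen's inequality and $\eps^{-1/d}\le2$
give $\E\tau(V)=n\tO(\eps)$.

For $b=1$, let $V$ be the set of cities that have no link in $\Opt(H)$.
Matching them in order along their tour costs at most $\tau(V)$.

For $b=2$, discard the exits and delete one link from each cycle. What is
left is a family of paths, some possibly single cities, covering all the
cities. Let $V$ be the set of their endpoints. Add a tour of $V$, which
makes the graph connected. The cities of odd degree lie in $V$, and
pairing them in order along that tour costs at most $\tau(V)$ more. The
resulting multigraph has an Euler circuit. Skipping repeated cities turns
the circuit into a tour without lengthening it.

In both cases $|V|$ is at most twice the number of defects, and the
length added is at most $2\tau(V)$.

\section{The first coefficients of the $1/d$ series}
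\label{app:coeffs}

In the notation of Section~\ref{sec:expand},
\[
T_1=S_1-\tfrac12S_0^2,\qquad T_2=S_2-S_0S_1+\tfrac13S_0^3,\qquad
S_0=y+y'.
\]
At order $s$, equation (\ref{formal}) is
$Y_1(y)-\frac12(y^2+m_2)=\Lambda_1$. Since $\langle Y_1\rangle=0$,
\[
\Lambda_1=-m_2,\qquad Y_1=\tfrac12(y^2-m_2),\qquad T_1-\Lambda_1=-yy'.
\]
At order $s^2$ it is $\langle T_2+\frac12y^2y'^2\rangle'=\Lambda_2$. We
average over $y$ as well. The double averages of $S_2$, $S_0S_1$, $S_0^3$
and $y^2y'^2$ are $0$, $m_3$, $2m_3$ and $m_2^2$ respectively. Hence
\[
\Lambda_2=-\tfrac13m_3+\tfrac12m_2^2 .
\]
Substituting $\Lambda_1$ and $\Lambda_2$ into (\ref{ansatz}) gives
(\ref{alphaseries}).

\end{document}
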